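\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{informaltheorem}{Informal Theorem}

\newcommand{\Crossing}{\textnormal{\textsc{Crossing}}}
\newcommand{\Grid}{\textnormal{\textsc{Grid}}}
\newcommand{\Hex}{\textnormal{\textsc{Hex}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\D}{\mathrm{D}}
\newcommand{\Ent}{\mathrm{H}}
\newcommand{\MI}{\mathrm{I}}
\newcommand{\E}{\mathbb{E}}

\title{On Crossing Curves and Planar Connectivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Alice holds a curve that starts below Bob's curve and ends above it, and the
two players want to locate a crossing. On an $m\times m$ grid, binary search
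does this with $O(\log^2 m)$ bits of communication. Br\^anzei and Nisan (2019)
met this problem in cake cutting, proved a lower bound of $\Omega(\log m)$, and
left the gap open. We close it: every deterministic protocol needs
$\Omega(\log^2 m)$ bits.

As a consequence, $st$-connectivity in the $n\times n$ grid and the winner of a
Hex position have monotone depth $\Theta(\log^2 n)$ and monotone formula size
$n^{\Theta(\log n)}$. The theorem of Karchmer and Wigderson on connectivity
therefore holds already for planar graphs. We also show that
$\eps$-perfect division for two agents with two cuts, and connected
$\eps$-envy-free division for four additive agents, both have deterministic
communication complexity $\Theta(\log^2(1/\eps))$.
\end{abstract}

\section{Introduction}

The crossing problem is the two-party form of the intermediate value theorem.
Alice and Bob each hold a sequence of $m+1$ heights between $0$ and $m$.
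Alice's sequence starts below Bob's and ends above it, and they must find a
step at which the sequences meet or change order. Br\^anzei and
Nisan~\cite{BN19} introduced the problem because it captures the communication
needed to cut a cake into two shares that two agents both consider equal. They
established the following.
\begin{itemize}
\item Binary search gives a deterministic protocol with $O(\log^2 m)$ bits, and
  every protocol needs $\Omega(\log m)$ bits.
\item With randomness, $O(\log m\log\log m)$ bits suffice.
\item If Alice's sequence increases and Bob's decreases, then $O(\log m)$ bits
  suffice deterministically.
\end{itemize}
They posed closing the gap for the general problem as an open question. Our
main result answers it for deterministic protocols.

\begin{informaltheorem}\label{inf:cross}
Binary search is optimal: the deterministic communication complexity of the
crossing problem is $\Theta(\log^2 m)$.
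\end{informaltheorem}

Our starting point is the work of Hollender, Maystre, and Risse~\cite{HMR26}.
They showed that a planar problem which resists the usual reductions can be
attacked through the crossing of two curves, a search problem first studied by
Adler, Daskalakis, and Demaine~\cite{ADD16}. They built curves that stay apart
except at a hidden location, and they planted such curves in a cake as a tiny
perturbation of the length measure. Their lower bounds are for queries and for
running time. Their instances are easy for two communicating players, since a
player who holds a whole curve can read off the hidden path that it encodes.
We use different curves, built
recursively. Each part of a hard curve is a smaller hard curve, added as a
perturbation to a coarser curve that the players share.

In the two-party setting, crossing curves are closely tied to monotone
circuits. Karchmer and Wigderson~\cite{KW90} proved that $st$-connectivity
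requires monotone depth $\Omega(\log^2 n)$. Their proof, and the later ones of
Grigni and Sipser~\cite{GS95} and of Raz and McKenzie~\cite{RM99}, use graphs
that are far from planar. We are not aware of an earlier superlogarithmic bound
for planar graphs. In the plane, a path and a cut are two curves that have to
cross, and we obtain the following.

\begin{informaltheorem}\label{inf:mon}
Connectivity in the planar grid, and deciding who has won a game of Hex,
require monotone depth $\Theta(\log^2 n)$ and monotone formulas of size
$n^{\Theta(\log n)}$.
\end{informaltheorem}

The planting technique of~\cite{HMR26} carries the bound back to cake
cutting. Three additive agents can find a connected $\eps$-envy-free division
with $O(\log(1/\eps))$ bits~\cite{BN19}. For four agents, Hollender and
Rubinstein~\cite{HR25} gave an upper bound of $O(\log^2(1/\eps))$ bits, and
Mackenzie and Suzuki~\cite{MS26} recently showed that $O(\log(1/\eps))$
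Robertson--Webb queries suffice, as they do for three agents. The known
communication lower bound was $\Omega(\log(1/\eps))$~\cite{BN19}. We show that
the fourth agent does increase the communication.

\begin{informaltheorem}\label{inf:cake}
Connected $\eps$-envy-free division for four additive agents, and
$\eps$-perfect division for two agents with two cuts, have deterministic
communication complexity $\Theta(\log^2(1/\eps))$.
\end{informaltheorem}

The crossing problem is binary search composed with the greater-than function.
Lifting theorems such as~\cite{RM99,CFKMP21} need the index gadget or a gadget
of low discrepancy, so they do not apply. Nor can any method that also bounds
randomized protocols, because of the randomized upper bound above. We use
instead the framework of Grigni and Sipser~\cite{GS95}, in which both players
draw their inputs from one dense set whose density is repeatedly restored. The
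new part is a way to restore density while keeping the two curves strictly
ordered on everything that is discarded.

Our bounds concern deterministic protocols only. They leave open the randomized
complexity of finding where two arbitrary grid paths meet. Similar
$O(\log^2 n)$ protocols are known for low-dimensional Sperner
problems~\cite{GKP21}, and the same question can be asked about them.

\section{Preliminaries}

Logarithms are to base two. Protocols are deterministic, and the output is
determined by the transcript.

\subsection{The \Crossing{} problem}

In $\Crossing(m)$, Alice holds $a_0,\dots,a_m$ and Bob holds $b_0,\dots,b_m$.
These are integers between $0$ and $m$, with $a_0=b_m=0$ and $a_m=b_0=m$. A
solution is an index $t\in\{0,\dots,m-1\}$ with
\[
  (a_t-b_t)(a_{t+1}-b_{t+1})\le 0 .
\]
The definition in~\cite{BN19} asks only for $a_0\le b_0$ and $a_m\ge b_m$, so a
lower bound for our version applies to theirs.

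\paragraph{Interpolation.}
Let $\bar a,\bar b\colon[0,1]\to[0,1]$ be the piecewise linear functions with
$\bar a(t/m)=a_t/m$ and $\bar b(t/m)=b_t/m$. Both are $m$-Lipschitz. If $t$ is
not a solution, then $a_t-b_t$ and $a_{t+1}-b_{t+1}$ are nonzero integers of
the same sign. Hence
\begin{equation}\label{eq:decode}
  s\in[t/m,(t+1)/m]\ \text{ and }\ |\bar a(s)-\bar b(s)|<1/m
  \quad\Longrightarrow\quad t\text{ is a solution.}
\end{equation}

\subsection{Monotone circuits}

The function $\Grid_n$ has a variable for each edge of the grid graph on
$\{0,\dots,n\}^2$. It equals $1$ if the edges present connect $(0,0)$ to
$(n,n)$. The function $\Hex_n$ has a variable for each vertex, and $(i,j)$ is
now also adjacent to $(i+1,j+1)$. It equals $1$ if the vertices present connect
the leftmost column to the rightmost one.

Monotone circuits have AND and OR gates of fan-in two. We use two classical
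results. The monotone depth of a monotone function $f$ equals the communication
complexity of finding an index $i$ with $x_i=1$ and $y_i=0$, when Alice holds
$x\in f^{-1}(1)$ and Bob holds $y\in f^{-1}(0)$~\cite{KW90}. A function with a
monotone formula of size $s$ has monotone depth $O(\log s)$~\cite{Weg83}.

\subsection{Cake cutting}

The cake is $[0,1]$. Each agent privately knows an additive valuation $v_i$,
given by a density of total mass $1$ that is bounded by a constant. Agents
communicate by broadcast. A \emph{connected $\eps$-envy-free} division gives
each agent one interval, which she values at least as much as any other agent's
interval, minus $\eps$. For two agents, an \emph{$\eps$-perfect division with
two cuts} consists of an interval and its complement, where both agents value
the interval within $\eps$ of $1/2$.

\subsection{Dense sets and entropy}

Let $S\subseteq\Omega_0\times\dots\times\Omega_n$ with all $\Omega_j$ finite.
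We write $x_{>j}$ for $(x_{j+1},\dots,x_n)$, and similarly $x_{\le j}$. If $z$
assigns values to the last few coordinates, then $S_z$ is the set of its
completions in $S$. We call $S$ \emph{$(d_0,\dots,d_n)$-dense} if $S_z$ is
$(d_0,\dots,d_{n-1})$-dense for at least a $2^{-d_n}$ fraction of all
$z\in\Omega_n$. A subset of the empty product is dense if it is nonempty.

Density is preserved when $S$ or the $d_j$ are increased. Unrolling the
definition, $S$ is $(d_0,\dots,d_n)$-dense if and only if the set of
$z\in\Omega_{i+1}\times\dots\times\Omega_n$ for which $S_z$ is
$(d_0,\dots,d_i)$-dense is itself $(d_{i+1},\dots,d_n)$-dense.

\begin{lemma}\label{lem:dense}
Let $S$ be $(d_0,\dots,d_n)$-dense. In items 3 and 4, let
$\Omega_j=\Omega_j'\times\Omega_j''$ for all $j$.
\begin{enumerate}
\item There is a random $X\in S$ with
  $\Pr[X_j=x_j\mid X_{>j}]\le 2^{d_j}/|\Omega_j|$ for all $j$ and $x_j$.
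\item If $S$ is partitioned into at most $2^\kappa$ classes, then some class is
  $(d_0+\kappa,\dots,d_n+\kappa)$-dense.
\item The projection of $S$ to $\prod_j\Omega_j'$ is $(d_0,\dots,d_n)$-dense.
\item For some fixing of the coordinates in $\prod_j\Omega_j''$, the resulting
  slice of $S$ is $(d_0',\dots,d_n')$-dense, where
  $d_j'=\sum_{k\le j}(d_k+1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on $n$. Call $z\in\Omega_n$ good if $S_z$ is
$(d_0,\dots,d_{n-1})$-dense. For item 1, draw $X_n$ uniformly from the good
values and recurse. For item 2, induction selects a class for each good $z$,
and some class is selected by a $2^{-\kappa}$ fraction of them. For item 3, the
good values project onto at least a $2^{-d_n}$ fraction of $\Omega_n'$, and we
recurse on one good preimage of each.

For item 4, we show that a uniformly random fixing works with probability at
least $2^{-d_n'}$, where $d'_{-1}=0$. Draw also a uniform $z'\in\Omega_n'$. By
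induction, the completions of $z'$ in the slice form a
$(d_0',\dots,d_{n-1}')$-dense set with probability at least
$2^{-d_n-d_{n-1}'}=2\cdot2^{-d_n'}$. So, with probability at least $2^{-d_n'}$
over the fixing, this holds for at least a $2^{-d_n'}$ fraction of the $z'$.
\end{proof}

\paragraph{Deficiency.}
For a random variable $X$ ranging over a given finite set $\mathcal X$, let
$\D(X\mid U)=\log|\mathcal X|-\Ent(X\mid U)$. This quantity is nonnegative, does
not decrease under further conditioning, and obeys the chain rule
$\D(X,Y\mid U)=\D(X\mid U)+\D(Y\mid X,U)$. Fano's inequality gives
\begin{equation}\label{eq:fano}
  \E\max_x\Pr[X=x\mid U]\le\frac{\D(X\mid U)+1}{\log|\mathcal X|}.
\end{equation}
The next lemma is an entropy version of the Cauchy--Schwarz inequality, using
the standard device of a conditionally independent copy.

\begin{lemma}\label{lem:copy}
Let $L=(L',L'')$ and $W$ be random variables, let $C$ be a function of $W$, and
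let $W'$ be a conditionally independent copy of $W$ given $(L,C)$. Then
$\D(L'\mid L'',W,W')\le2\,\D(L'\mid L'',W)$.
\end{lemma}

\begin{proof}
The difference $\D(L'\mid L'',W,W')-\D(L'\mid L'',W)$ equals
\begin{align*}
  \Ent(W'\mid L'',W)-\Ent(W'\mid L,W)
  &\le\Ent(W'\mid L'',C)-\Ent(W'\mid L,C)\\
  &=\MI(L';W\mid L'',C)\\
  &=\Ent(L'\mid L'',C)-\Ent(L'\mid L'',W)\le\D(L'\mid L'',W).\qedhere
\end{align*}
\end{proof}

\begin{lemma}\label{lem:back}
Let $L=(L_0,\dots,L_{i-1})$ range over $\Omega_0\times\dots\times\Omega_{i-1}$,
and suppose that $\D(L_j\mid L_{>j},U)\le\gamma_j$ for all $j$. With probability
at least $7/8$ over $U$, the support of $L$ given $U$ is
$(d_0,\dots,d_{i-1})$-dense, where $d_j=16i(\gamma_j+2)$.
\end{lemma}

\begin{proof}
Let $\iota_j=\log(|\Omega_j|\cdot\Pr[L_j\mid L_{>j},U])$, evaluated at the random
outcome. Its mean is at most $\gamma_j$. Its negative part has mean at most $1$,
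because $r\log(1/r)\le1$ for $0<r\le1$. By Markov's inequality, the outcomes
$(U,L)$ with $\iota_j>16i(\gamma_j+1)$ for some $j$ have total probability at
most $1/16$. Delete them.

Next, for $j=0,\dots,i-1$ in turn, delete all outcomes whose value of
$(U,L_{>j})$ gives the remaining outcomes conditional probability below
$1/(16i)$. Each pass deletes probability at most $1/(16i)$, so probability at
least $7/8$ remains at the end.

Consider a value of $(U,L_{>j})$ that survives pass $j$. Its surviving values of
$L_j$ have total conditional probability at least $1/(16i)$, and each has
conditional probability at most $2^{16i(\gamma_j+1)}/|\Omega_j|$. They therefore
make up at least a $2^{-d_j}$ fraction of $\Omega_j$. By induction on $j$, the
surviving completions of this value form a $(d_0,\dots,d_j)$-dense set. The
case $j=i-1$ is the lemma.
\end{proof}

\section{Connections to Planar Connectivity and Cake Cutting}

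The two theorems of this section are proved by reductions from \Crossing{}. The
lower bound for \Crossing{} itself is Theorem~\ref{thm:main} in the next
section.

\subsection{Planar connectivity}

\begin{theorem}\label{thm:monotone}
Both $\Grid_n$ and $\Hex_n$ have monotone depth $\Theta(\log^2 n)$ and monotone
formula size $n^{\Theta(\log n)}$.
\end{theorem}

\begin{proof}
Repeated squaring of the adjacency matrix gives depth $O(\log^2 n)$, and hence
formula size $n^{O(\log n)}$. By~\cite{Weg83}, it remains to bound the depth
from below.

Take an instance of $\Crossing(m)$ with $m=\lfloor\sqrt{n/5}\rfloor$. Alice
draws a grid path from $(0,0)$ to $(n,n)$ through the points
$(k,\lfloor n\bar a(k/n)\rfloor)$, moving from each to the next by one step to
the right followed by vertical steps. Bob uses $\bar b$ in the same way to draw
a path from $(0,n)$ to $(n,0)$. Every vertex $(k,h)$ of Alice's path has
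$|h-n\bar a(k/n)|\le m+1$, and likewise for Bob. At a common vertex we thus have
$|\bar a(k/n)-\bar b(k/n)|\le2(m+1)/n<1/m$, which gives a solution
by~\eqref{eq:decode}.

For $\Hex_n$, Alice sets exactly the vertices of her path to $1$, and Bob sets
exactly the vertices of his path to $0$. Her input is accepted. His is
rejected, because by planarity every left-to-right path meets his path. A
variable that is $1$ for her and $0$ for him is a common vertex.

For $\Grid_n$, Alice sets exactly the edges of her path to $1$, and Bob sets
exactly the edges touching his path to $0$. Again her input is accepted and his
is rejected. An edge that is $1$ for her and $0$ for him has an endpoint on both
paths, and Bob names this endpoint with one more bit. By~\cite{KW90} and
Theorem~\ref{thm:main}, both depths are $\Omega(\log^2 m)=\Omega(\log^2 n)$.
\end{proof}

\subsection{Cake cutting}

\begin{theorem}\label{thm:cake}
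Finding an $\eps$-perfect division with two cuts for two agents, and finding a
connected $\eps$-envy-free division for four agents, both have communication
complexity $\Theta(\log^2(1/\eps))$. The lower bounds hold even when all
densities take values in $[1/2,4]$.
\end{theorem}

The upper bounds are those of~\cite{BN19} and~\cite{HR25}, respectively. We now
prove the lower bounds.

\paragraph{High-level idea.}
As in~\cite{HMR26}, we start from simple valuations that confine the cuts to
known regions, and plant the two curves there as a small perturbation. For four
agents we also give each agent two favorite regions, arranged in a cycle, so
that only two assignments of pieces are possible. This device appears
in~\cite{KRS26,MS26}.

\paragraph{The perturbations.}
Let $\rho=10^{-5}$, let $m=\lfloor\sqrt{\rho/(25\eps)}\rfloor$, and let
$\gamma=\rho/(2m)$. For small $\eps$ we have $2\eps\le\rho$ and
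$12\eps<\gamma/m$. Take an instance of $\Crossing(m)$. For $|s|\le\rho$, put
$\hat s=(s+\rho)/(2\rho)$ and
\[
  \psi(s)=2s-\gamma\,\bar a(\hat s),\qquad
  \chi(s)=-\gamma\,\bar b(\hat s)/2 .
\]
Extend both functions linearly so that they reach $0$ at $\pm9\rho$, and let
them vanish beyond these points. Alice knows $\psi$ and Bob knows $\chi$. Both
are at most $3\rho$ in absolute value. The slopes of $\psi$ lie in
$[-1/4,9/4]$, and those of $\chi$ lie in $[-1/8,1/8]$. Define
\[
  F(s)=\psi(s)-2\chi(s)-2s .
\]

\begin{claim}\label{clm:F}
Any $s$ with $|F(s)|\le12\eps$ yields a solution of the \Crossing{} instance.
\end{claim}

\begin{proof}
For $s\le-\rho$ we have $\psi(s)-2\chi(s)\ge-2\rho+\gamma$, so $F(s)\ge\gamma$.
Symmetrically, $F(s)\le-\gamma$ for $s\ge\rho$. Hence $|s|<\rho$, where
$F(s)=\gamma(\bar b(\hat s)-\bar a(\hat s))$. Now apply~\eqref{eq:decode}.
\end{proof}

\paragraph{Perfect division.}
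Let Alice value $[0,t]$ at $t+\psi(t-\frac14)$, and let Bob value it at
$t+\frac12\min\{t,1-t\}+\chi(t-\frac14)$. Consider the interval of an
$\eps$-perfect division. By Alice's valuation its length is at least $0.49$. It
must contain $1/2$, since otherwise Bob would value it at no more than $1/4$ or
at no less than $0.7$. Write it as $[\frac14+s,\frac34+z]$. The two agents value
it at
\[
  \tfrac12+z-s-\psi(s)\qquad\text{and}\qquad
  \tfrac12+\tfrac12\bigl(z-3s-2\chi(s)\bigr).
\]
Both numbers are within $\eps$ of $1/2$, so $|F(s)|\le3\eps$. By
Claim~\ref{clm:F}, the division solves $\Crossing(m)$.

\paragraph{Envy-free division.}
Let $\beta=10^{-3}$. Each agent values $[0,t]$ at $t$ plus the perturbation in
the table below. In addition, each of her two favorite quarters of the cake
carries a bonus of $\beta$, spread uniformly over the middle half of that
quarter.
\begin{center}
\begin{tabular}{cccc}
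agent & simulated by & perturbation & favorite quarters\\ \hline
1 & Bob & $\chi(t-1/4)$ & 1, 2\\
2 & Bob & $\chi(t-3/4)$ & 3, 4\\
3 & Alice & $\psi(t-1/4)$ & 2, 4\\
4 & Alice & $\psi(t-3/4)$ & 1, 3
\end{tabular}
\end{center}
Dividing by $1+2\beta$ normalizes these valuations and leaves all densities in
$[1/2,4]$. An $\eps$-envy-free division for the normalized valuations is
$\eps'$-envy-free for the unnormalized ones, where $\eps'=2\eps\le\rho$. We work
with the latter. Let the cuts be $j/4+z_j$ for $j=1,2,3$, and let the pieces be
$A_1,\dots,A_4$ from left to right.

Every value is within $3\beta$ of the length of the interval. So any two pieces
differ in length by at most $7\beta$, and $|z_j|\le21\beta<1/16$. In particular,
$A_j$ contains the middle half of quarter $j$. Thus $v_i(A_j)$ is within $6\rho$
of the length of $A_j$ plus the bonus, if any, of agent $i$ in quarter $j$.

Some assignment gives every agent a favorite quarter. By $\eps'$-envy-freeness,
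its total value exceeds that of the actual assignment by at most $4\eps'$. Since
$48\rho+4\eps'<\beta$, the actual assignment also gives every agent a favorite
quarter. So agents $1,2,3,4$ receive either $A_1,A_4,A_2,A_3$ or
$A_2,A_3,A_4,A_1$. With $G(s)=s+\chi(s)$ and $\Psi(s)=s+\psi(s)$, we have
\begin{align*}
  v_1(A_1)-v_1(A_2)&=2G(z_1)-z_2, &
  v_3(A_2)-v_3(A_4)&=z_2+z_3-\Psi(z_1),\\
  v_2(A_4)-v_2(A_3)&=z_2-2G(z_3), &
  v_4(A_3)-v_4(A_1)&=\Psi(z_3)-z_2-z_1 .
\end{align*}
In the first case all four differences are at least $-\eps'$. In the second case
all four are at most $\eps'$.

Let $s$ be the solution of $2G(s)=z_2$. In the first case, the left column gives
$z_1\ge s-\eps'$ and $z_3\le s+\eps'$. As $\Psi$ is increasing and
$4$-Lipschitz, the differences in the right column are then at most
$-F(s)+5\eps'$ and $F(s)+5\eps'$. Hence $|F(s)|\le6\eps'=12\eps$. The second
case gives the same bound, with all inequalities reversed. Bob can compute $s$,
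and by Claim~\ref{clm:F} he can announce a solution with $O(\log m)$ more bits.

Since $m=\Theta(\eps^{-1/2})$, Theorem~\ref{thm:cake} follows from
Theorem~\ref{thm:main}.\qed

\section{A Lower Bound for the \Crossing{} Problem}

\begin{theorem}\label{thm:main}
Every deterministic protocol for $\Crossing(m)$ uses $\Omega(\log^2 m)$ bits.
\end{theorem}

Section~\ref{sec:instances} describes the hard instances.
Section~\ref{sec:adversary} derives the theorem from a cleaning lemma, which is
proved in Section~\ref{sec:cleaning}.

\subsection{Description of the Hard Instances}\label{sec:instances}

\paragraph{High-level idea.}
Let $J=\Theta(\log m)$. As in~\cite{GS95}, both players take their inputs from
the same dense set $S$. Following the protocol for $J$ bits makes $S$ sparser,
and we regain density by discarding part of the horizontal axis. We want to do
this $\Omega(J)$ times.

The curves must be strictly ordered on whatever we discard, and this cannot be
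arranged around a single remaining interval. For example, with $O(J)$ bits a
protocol can ensure that all curves in $S$ have the same first three moments.
Any two distinct ones then cross at least three times. We therefore keep many
intervals alive, and accept whichever order arises between them.

A curve is a sum of labels, each of which raises it on a dyadic interval. If the
players differ on a label, then all less significant labels on that interval
become irrelevant. Projecting them away is what restores density. This does not
help labels of the same or higher significance, so the labels come in tiers, and
tier $i$ is used to clean the tiers below it. As in a binary counter, tier $i$
is needed only once every $2^i$ rounds. We can therefore afford to spend
$O(i^4)$ levels of the dyadic tree on each use.

\paragraph{Parameters.}
Let $c\ge6$ be an integer constant, fixed below. Let $N\ge1$ and $J=2^{N+c}$.
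For $1\le i\le N$, define
\begin{gather*}
  \lambda_0=J,\qquad \lambda_i=2^{i+10}\lambda_{i-1},\qquad
  K_0=2^{4J},\qquad K_i=2^{J/2^i},\\
  g_i=128\lambda_i/\log K_i,\qquad \tau_i=2+\log g_i,\qquad
  H_i=1+(2^{15}i^2+1)\tau_i .
\end{gather*}
Then $\tau_i=9+i+i(i+21)/2$, so $H_i=O(i^4)$ depends on $i$ alone. Choose $c$
with $2^c\ge\sum_{i\ge1}2^{-i}H_i$. Note that $\log K_i\ge64$ and $J\ge64N$.

\paragraph{The curves.}
The nodes of the complete binary tree of depth $J$ are the binary words of
length at most $J$. Number its leaves $1,\dots,\ell$ from left to right, where
$\ell=2^J$. A \emph{labeling} $x$ gives each node $v$ a label
$x_{v,j}\in\{0,\dots,K_j-1\}$ for each \emph{tier} $j=0,\dots,N$. Let $u_0=1$
and $u_{j+1}=(J+1)K_ju_j$. The curve of $x$ at leaf $t$ is
\[
  h_x(t)=\sum_{j=0}^N u_j\sum_{v}x_{v,j},
\]
where $v$ runs over the path from the root to $t$, including both ends. The
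tiers below $i$ together contribute less than $u_i$. So the sign of
$h_x(t)-h_y(t)$ is decided by the highest tier in which the inner sums differ.
Also, $h_x(t)<u_{N+1}\le2^{6J}$.

\paragraph{Games.}
A \emph{frontier} is a nonempty set $V$ of nodes $v_1,\dots,v_q$ of equal depth,
listed from left to right. Its \emph{height} is $J$ minus this depth. The nodes
in the subtrees rooted at $V$ are \emph{live}. The $q$ subtrees split the
remaining positions of $\{0,\dots,\ell+1\}$ into \emph{gaps} $0,\dots,q$, some
of which may be empty. Let $\Omega_j$ be the set of assignments to the tier-$j$
labels of the live nodes.

A \emph{game} consists of a frontier, signs $\sigma_0,\dots,\sigma_q\in\{-1,+1\}$
with $\sigma_0=-1$ and $\sigma_q=+1$, and a set
$S\subseteq\Omega_0\times\dots\times\Omega_N$. Alice receives $x\in S$ and Bob
receives $y\in S$. A position in gap $k$ has sign $\sigma_k$. A live leaf $t$ has
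the sign of $h_x(t)-h_y(t)$, possibly zero, where only live nodes are summed.
The players must output $t\in\{0,\dots,\ell\}$ such that the signs at $t$ and
$t+1$ have product at most $0$. The \emph{cost} of the game is the communication
complexity of this task. The game is \emph{$d$-dense} if $S$ is.

In the \emph{initial game}, the frontier is the root and $S$ contains all
labelings. This game is a special case of $\Crossing(m)$ whenever $m\ge2^{6J}$.
Indeed, take $a_t=h_x(t)$ and $b_t=h_y(t)$ for $1\le t\le\ell$, and take $a_t=m$
and $b_t=0$ for $t>\ell$.

\paragraph{Lines.}
Let $\xi$ be a nonzero vector with entries in $\{-1,0,1\}$, indexed by the live
leaves and viewed as a change to their tier-$0$ labels. Partition $\Omega_0$ into
\emph{$\xi$-lines}, where two points are on the same line if they differ by an
integer multiple of $\xi$. The first point of a line has, at some leaf in the
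support of $\xi$, a label at the end of its range prescribed by $\xi$. Therefore
\begin{equation}\label{eq:lines}
  \text{there are at most }\ |\mathrm{supp}\,\xi|\cdot|\Omega_0|/K_0\
  \text{ lines.}
\end{equation}

\subsection{The Adversary Argument}\label{sec:adversary}

\begin{lemma}\label{lem:end}
A $d$-dense game with $d_0\le J$ has positive cost.
\end{lemma}

\begin{proof}
Suppose that one output $t$ is correct on all inputs. If neither $t$ nor $t+1$
is a live leaf, then they lie in the same gap, and $t$ is wrong. Otherwise, let
$\xi$ be the indicator vector of the live leaves among $t$ and $t+1$. Some fixing
of the tiers above $0$ leaves at least $2^{-J}|\Omega_0|>2|\Omega_0|/K_0$
elements of $S$. By~\eqref{eq:lines}, there are $x,y\in S$ that differ by a
positive multiple of $\xi$. On input $(x,y)$ the live leaves among $t$ and $t+1$
have sign $+1$, and on input $(y,x)$ they have sign $-1$. So $t$ is wrong on one
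of these inputs.
\end{proof}

\begin{lemma}\label{lem:talk}
Given a $d$-dense game of cost $C$, there is a $(d_0+J,\dots,d_N+J)$-dense game
on the same frontier with cost at most $\max\{C-J,0\}$.
\end{lemma}

\begin{proof}
Partition $S$ by the first $J$ bits that an optimal protocol exchanges on input
$(x,x)$, padding short transcripts. By the rectangle property, the same bits are
exchanged on $(x,y)$ whenever $x$ and $y$ are in the same class. Keep the class
given by Lemma~\ref{lem:dense}(2).
\end{proof}

\begin{lemma}[Cleaning]\label{lem:clean}
Let $1\le i\le N$. Consider a $d$-dense game of height at least $H_i$, with
$d_0\le2\lambda_0$, $d_i\le2\lambda_i$, and $d_j\le256\lambda_j$ for all $j$.
Then there is a $d'$-dense game whose cost is no larger and whose height is
smaller by at most $H_i$, where
\[
  d_j'=\begin{cases}
    \lambda_j & \text{if } j<i,\\
    133\lambda_i & \text{if } j=i,\\
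    d_j+513\lambda_{j-1} & \text{if } j>i.
  \end{cases}
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Start from the initial game and run rounds $n=1,\dots,2^N-1$. In round $n$, let
$2^{i-1}$ be the largest power of two dividing $n$. Apply Lemma~\ref{lem:talk},
and then Lemma~\ref{lem:clean} with this $i$. Each $i$ is used $2^{N-i}$ times,
and $\sum_i2^{N-i}H_i\le J$, so the height is always sufficient.

We claim that after round $n$ the game is $d$-dense with $d_0=\lambda_0$ and, for
$j\ge1$,
\[
  d_j\le\begin{cases}
    (1+n_j/2^j)\,\lambda_j & \text{if } n_j<2^{j-1},\\
    (133+n_j/2^j)\,\lambda_j & \text{otherwise,}
  \end{cases}
  \qquad\text{where } n_j=n\bmod2^j .
\]
This holds for $n=0$. Assume that it holds for $n-1$. We have
$(n-1)\bmod2^i<2^{i-1}$, so after Lemma~\ref{lem:talk} the hypotheses of
Lemma~\ref{lem:clean} are met. For $j<i$ we have $n_j=0$, and for $j=i$ we have
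$n_j=2^{j-1}$, so the claimed bounds hold for these $j$. For $j>i$, the residue
$n_j$ grows by one and stays in the same case. Meanwhile $d_j$ grows by at most
$J+513\lambda_{j-1}\le2^{10}\lambda_{j-1}=\lambda_j/2^j$. This proves the claim.

By Lemma~\ref{lem:end}, the final game has positive cost. So the initial game
costs more than $(2^N-1)J\ge J^2/2^{c+1}$. Given a large $m$, take the largest
$N$ with $2^{6J}\le m$. Then $J\ge(\log m)/12$, and the theorem follows.
\end{proof}

\subsection{Proof of the Cleaning Lemma}\label{sec:cleaning}

Fix $i$ and the game $(V,\sigma,S)$, and write $g=g_i$ and $\tau=\tau_i$. All
labels below belong to nodes that are live in this game. The hypotheses give
\begin{equation}\label{eq:sums}
  d_0+\dots+d_j\le512\lambda_j\quad\text{for all }j,\qquad
  d_0+\dots+d_i\le3\lambda_i .
\end{equation}

\paragraph{Blocks and shifts.}
The following notions depend on a nonempty word $w$ with $|w|+\tau\le H_i$. For
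$s\in\{0,1\}^\tau$, \emph{block $s$} is the union of the subtrees rooted at
$vws$ for $v\in V$. Labels of tiers below $i$ that lie in some block are
\emph{inner}. All other labels of tiers at most $i$ are \emph{outer}. Let
$\mathcal A$ be the set of the $g$ words in $\{0,1\}^\tau$ that end in $01$. No
two of them are consecutive, and none is the first or the last word.

For a leaf $t$ below $v_k$, let $\xi(t)=\sigma_{k-1}$ if $t$ is to the left of
the subtree of $v_kw$, let $\xi(t)=\sigma_k$ if it is to the right, and let
$\xi(t)=0$ otherwise. A \emph{shift} $\delta$ consists of an integer $\delta_*$
and a residue $\delta_s$ modulo $K_i$ for each $s\in\mathcal A$. It adds
$\delta_*\xi$ to the tier-$0$ labels of the leaves. It also adds $\delta_s$,
modulo $K_i$, to the tier-$i$ label of $vws$ for every $v\in V$ and
$s\in\mathcal A$. Thus a shift changes only outer labels.

A shift \emph{kills} block $s$ if $s\in\mathcal A$ and $\delta_s\ne0$. The inner
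labels of killed blocks are \emph{free}, and the other inner labels are
\emph{kept}. Let $z$ assign the tiers above $i$, and let $o$ assign the outer
labels. Define $T(z,o)$ to be the set of assignments $p$ to the kept labels such
that both $(p,o,z)$ and $(p,o-\delta,z)$ can be completed to elements of $S$. The
two completions may differ on the free labels.

\begin{claim}\label{clm:core}
Suppose that $S_z$ is $(d_0,\dots,d_i)$-dense. Then there are a word $w$ as above
and a shift $\delta$ with $0<\delta_*<K_0$ such that $T(z,o)$ is
$(\lambda_0,\dots,\lambda_{i-1})$-dense for at least a $2^{-132\lambda_i}$
fraction of all $o$.
\end{claim}

\begin{proof}
Let $X\in S_z$ be the random variable given by Lemma~\ref{lem:dense}(1).

\smallskip\noindent\emph{Step 1: choosing $w$.}
For a word $w$ and a tier $j<i$, let $X^w_{\le j}$ consist of the labels of tiers
at most $j$ in the subtrees rooted at $vw$ for $v\in V$. Put
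\[
  f_j(w)=\D\bigl(X^w_{\le j}\mid\text{all other labels of }X\bigr).
\]
By the chain rule, extending $w$ cannot increase $f_j(w)$. For the empty word,
$f_j$ equals $\D(X_{\le j}\mid X_{>j})$, which is at most $512\lambda_j$
by~\eqref{eq:sums}.

Let $\eta_j=\lambda_j/(64i)$, and start with the one-letter word $w=0$. As long
as $f_j(ws)<f_j(w)-\eta_j$ for some $j<i$ and $s\in\{0,1\}^\tau$, replace $w$ by
$ws$. Each $j$ causes at most $2^{15}i$ replacements. So we stop at a word with
$|w|+\tau\le H_i$ and
\begin{equation}\label{eq:flat}
  f_j(w)-f_j(ws)\le\eta_j\qquad\text{for all }j<i\text{ and }s\in\{0,1\}^\tau .
\end{equation}

\smallskip\noindent\emph{Step 2: choosing a block to forget.}
Call two assignments equivalent if they differ by a shift, and write
$[\,\cdot\,]$ for the equivalence class. Let $r_s$ be the tier-$i$ label of
$v_1ws$ in $X$, and let $r=(r_s)_{s\in\mathcal A}$. Let $\widetilde X$ be the
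class of $X$ under the shifts with $\delta_*=0$. Then $\widetilde X$ determines
$[X]$, and $X\mapsto(\widetilde X,r)$ is a bijection onto a product set. Hence
\[
  \sum_{s\in\mathcal A}\D(r_s\mid[X])\le\D(r\mid[X])
  \le\D(r\mid\widetilde X)\le\D(X)\le3\lambda_i .
\]
Fix $s_0\in\mathcal A$ with $\D(r_{s_0}\mid[X])\le3\lambda_i/g$.

Write $X=(L,B,W)$. Here $B$ consists of the inner labels of block $s_0$, $L$ of
the other inner labels, and $W$ of the outer labels. For $j<i$, expand $f_j(w)$
by the chain rule. Take first the outer labels in $X^w_{\le j}$, then
$L_{\le j}$, and then $B_{\le j}$. The first term is nonnegative, the second is
$\D(L_{\le j}\mid L_{>j},B_{>j},W)$, and the third is $f_j(ws_0)$. So
\eqref{eq:flat} gives
\begin{equation}\label{eq:small}
  \D(L_{\le j}\mid L_{>j},W)\le\eta_j .
\end{equation}

\smallskip\noindent\emph{Step 3: resampling the outer labels.}
Let $W'$ be a conditionally independent copy of $W$ given $(L,[W])$. Let $\delta$
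be the unique shift with $W'=W-\delta$. The pairs $(L,W)$ and $(L,W')$ have the
same distribution, so each can be completed on $B$ to an element of $S_z$. We
consider three events.
\begin{enumerate}
\item[(a)] \emph{$\delta_{s_0}\ne0$.} Two independent samples from a distribution
  agree with probability at most its largest atom. As $(L,[W])$ is a function of
  $[X]$, inequality~\eqref{eq:fano} shows that (a) fails with probability at most
  \[
    \frac{3\lambda_i/g+1}{\log K_i}\le\frac3{128}+\frac1{64}\le\frac1{16}.
  \]
\item[(b)] \emph{$\delta_*>0$.} Let $P$ be the position of $X_0$ along its
  $\xi$-line, which is a function of $W$. We have $\delta_*=0$ exactly when $W$
  and $W'$ give the same position. The pair $(L,[W])$ is determined by $X_{>0}$
  and the line of $X_0$, and conditioning on more can only raise the expected
  largest atom. So, by~\eqref{eq:lines},
  \[
    \Pr[\delta_*=0]\le\E\max_k\Pr[P=k\mid L,[W]]
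    \le\E\sum_{\text{lines }\Lambda}\max_{x_0\in\Lambda}\Pr[X_0=x_0\mid X_{>0}]
    \le\frac{\ell\,2^{d_0}}{K_0}\le\frac1{16}.
  \]
  Exchanging $W$ and $W'$ negates $\delta_*$, so (b) has probability at least
  $15/32$.
\item[(c)] \emph{The support of $L$ given $(W,W')$ is
  $(\lambda_0,\dots,\lambda_{i-1})$-dense.} By Lemma~\ref{lem:copy}
  and~\eqref{eq:small},
  \[
    \D(L_j\mid L_{>j},W,W')\le\D(L_{\le j}\mid L_{>j},W,W')\le2\eta_j .
  \]
  Since $16i(2\eta_j+2)=\lambda_j/2+32i\le\lambda_j$, Lemma~\ref{lem:back} shows
  that (c) has probability at least $7/8$.
\end{enumerate}
The three events hold together with probability at least $1/4$. When they do,
block $s_0$ is killed, so the labels in $B$ are free. The projection of the
support in (c) to the kept labels is then contained in $T(z,W)$. By
Lemma~\ref{lem:dense}(3), $T(z,W)$ is $(\lambda_0,\dots,\lambda_{i-1})$-dense.

\smallskip\noindent\emph{Step 4: fixing the shift.}
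There are at most $K_0K_i^g=2^{4J+128\lambda_i}$ shifts with $0<\delta_*<K_0$.
For one of them, then, $T(z,W)$ is dense as required with probability at least
$2^{-2-4J-128\lambda_i}\ge2^{-129\lambda_i}$. By Lemma~\ref{lem:dense}(1)
and~\eqref{eq:sums}, no value of $W$ has more than $2^{3\lambda_i}$ times its
probability under the uniform distribution. The claim follows.
\end{proof}

\paragraph{Density of the new game.}
The assignments $z$ to which Claim~\ref{clm:core} applies form a
$(d_{i+1},\dots,d_N)$-dense set. There are at most
$2^{J+1}K_0K_i^g\le2^{129\lambda_i}$ pairs $(w,\delta)$. By
Lemma~\ref{lem:dense}(2), a single pair works for a
$(d_{i+1}+129\lambda_i,\dots,d_N+129\lambda_i)$-dense set of assignments $z$. Fix
this pair. Let $Y$ be the set of all $(o,z)$ for which $T(z,o)$ is
$(\lambda_0,\dots,\lambda_{i-1})$-dense. Treating the outer labels as one factor,
$Y$ is
\[
  (132\lambda_i,\ d_{i+1}+129\lambda_i,\ \dots,\ d_N+129\lambda_i)\text{-dense}.
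\]

The new frontier $V'$ consists of the nodes $vws$ such that $v\in V$ and block
$s$ is not killed. Its height is smaller than that of $V$ by at most $H_i$. Use
Lemma~\ref{lem:dense}(4) on $Y$ to fix all labels in $(o,z)$ whose nodes are not
live for $V'$, and call these labels \emph{fixed}. Every label now is fixed, is
free, or belongs to a node that is live for $V'$. The shift $\delta$ changes only
fixed labels.

Let $S'$ be the set of assignments $x$ to the labels of the new live nodes that
have two completions $\alpha(x),\beta(x)\in S$, where $\alpha(x)$ uses the fixed
labels and $\beta(x)$ uses the fixed labels shifted by $-\delta$. Every element
of the chosen slice of $Y$ has a $(\lambda_0,\dots,\lambda_{i-1})$-dense set of
completions in $S'$. So $S'$ is dense with parameter $\lambda_j$ in each tier
$j<i$, and with parameter $132\lambda_i+1\le133\lambda_i$ in tier $i$. In a tier
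$j>i$, its parameter is at most
\[
  d_j+133\lambda_i+130(j-i)\lambda_i+\sum_{i<k<j}d_k\ \le\ d_j+513\lambda_{j-1}.
\]
For $j=i+1$ the last inequality is immediate. For $j>i+1$ it follows
from~\eqref{eq:sums} and $263(j-i)\lambda_i\le\lambda_{j-1}$.

\paragraph{Correctness.}
It remains to choose signs for the new gaps so that the cost does not increase.
Given $x,y\in S'$, the players run the old protocol on $\alpha(x)$ and
$\beta(y)$. Each leaf $t$ that was live in the old game is of one of three kinds.
\begin{enumerate}
\item The leaf is still live. On its path, all labels above the new frontier are
  fixed and unshifted, so they cancel. Its old sign is therefore its sign in the
  new game on input $(x,y)$.
\item The leaf lies below $v_k$ but not below $v_kw$. All labels on its path are
  fixed, and only its own tier-$0$ label is shifted. The curves differ at $t$ by
  $\delta_*\xi(t)$. Since $\delta_*>0$, its sign is that of the old gap on the
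  same side of $v_kw$.
\item The leaf lies below $vws$ for a killed block $s$. The labels of tiers at
  least $i$ on its path are fixed. They agree in $\alpha(x)$ and $\beta(y)$,
  except for the tier-$i$ label of $vws$, where they differ. That label decides
  the sign, whatever the free labels are. So the sign is nonzero, is the same for
  all leaves below $vws$, and does not depend on $x$ or $y$.
\end{enumerate}
The first and last blocks are never killed, and no two killed blocks are
consecutive. So each nonempty new gap is either a single killed subtree, or an
old gap together with the adjacent leaves of the second kind. In both cases all
its positions have one sign, independent of $x$ and $y$, and we give the gap this
sign. Empty gaps get the sign $+1$.

Every position now has the same sign in the new game on $(x,y)$ as in the old
game on $(\alpha(x),\beta(y))$. The old protocol therefore solves the new game.
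This proves Lemma~\ref{lem:clean}, and with it Theorem~\ref{thm:main}.\qed

\end{document}
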